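\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\qn}[1]{\langle #1\rangle}

\begin{document}

\title{A proof of the Lyons--Pemantle--Peres monotonicity conjecture\\ for all leafless offspring laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lyons--Pemantle--Peres conjecture in full. On every supercritical Galton--Watson tree without leaves and with finite mean offspring $m$, the speed $\ell$ of the $\lambda$-biased random walk is continuously differentiable and satisfies $\ell'(\lambda)<0$ for all $\lambda\in(0,m)$. The same method shows that, at every such bias, the speed is strictly increasing in the offspring law. This answers a question of Ben Arous, Fribergh and Sidoravicius.
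\end{abstract}

\tableofcontents

\section{Introduction}

Consider a Galton--Watson tree $\CT$ with root $o$, whose offspring variable $Z$ takes values in $\{1,2,\dots\}$ and has mean $m\in(1,\infty)$. Attach an extra parent $o^*$ to the root. For $\lambda>0$, the $\lambda$-biased random walk $(\xi_k)$ starts at $o$, is reflected at $o^*$, and from any other vertex $v$ with $Z(v)$ children it moves
\[
\text{to the parent with probability }\frac{\lambda}{\lambda+Z(v)},\qquad
\text{to each child with probability }\frac{1}{\lambda+Z(v)} .
\]
For $\lambda\in(0,m)$ the walk is almost surely transient \cite{Lyo90}, and the speed
\[
\ell(\lambda)=\lim_{k\to\infty}\frac{|\xi_k|}{k}
\]
exists almost surely and is a positive constant \cite{LPP96}. The extra vertex does not affect its value \cite[Lemma 1]{SWX25}. Lyons, Pemantle and Peres conjectured that $\ell$ is monotone in $\lambda$; see \cite{LPP96} and \cite[Question 2.1]{LPP97}. We prove this with no further assumption on $Z$.

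\begin{theorem}\label{thm:main}
Let $Z\ge1$ almost surely and $1<m=\E Z<\infty$. Then $\ell$ is continuously differentiable on $(0,m)$, and
\[
\ell'(\lambda)<0\qquad\text{for all }\lambda\in(0,m).
\]
\end{theorem}

The assumption $Z\geq 1$ cannot be dropped, because on trees with leaves the speed vanishes for small $\lambda$ \cite{LPP96}. Our estimates also settle a companion question from \cite{BFS14}.

\begin{theorem}\label{thm:offspring}
Let $Z$ and $\tilde Z$ both be as in Theorem~\ref{thm:main}, with speeds $\ell$ and $\tilde\ell$. If $\tilde Z$ stochastically dominates $Z$ and their laws differ, then $\tilde\ell(\lambda)>\ell(\lambda)$ for all $\lambda\in(0,\E Z)$.
\end{theorem}

Several partial results precede Theorem~\ref{thm:main}. Monotonicity was proved for $\lambda\le1/1160$ by Ben Arous, Fribergh and Sidoravicius \cite{BFS14}, for $\lambda\le1/2$ by A\"id\'ekon \cite{Aid13}, and for $\lambda\le m_1/(1+\sqrt{1-1/m_1})$, when $Z\ge m_1\ge2$, by Song, Wang and Xiang \cite{SWX25}. Mandarapu and Kunkunuru \cite{MK26} reached $\lambda\le1.755$ for $Z$ uniform on $\{2,3\}$ with computer assistance. The closest work is that of Schwarzfischer \cite{Sch26}, who covers all $\lambda\in(0,m)$ when $Z\ge4$. He states that his technique extends to $Z\ge2$, and leaves the case $\P(Z=1)>0$ open. Differentiability of $\ell$ was known under an exponential moment assumption \cite{BT20} and for $Z\geq4$ \cite{Sch26}. Theorem~\ref{thm:offspring} was proved by Mehrdad, Sen and Zhu \cite{MSZ15} for $\lambda$ below a threshold that depends on the two laws.

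We now describe the method. As in \cite{Aid13,SWX25,Sch26}, we start from A\"id\'ekon's formula \cite{Aid14}, which expresses $\ell$ through the law of the escape probability
\[
X=X_\lambda(\CT)=\P(\xi\text{ never visits }o^*\mid\CT).
\]
If $X_1,\dots,X_Z$ are the escape probabilities of the subtrees rooted at the children of $o$, then
\begin{equation}\label{eq:rec}
X=\frac{S}{\lambda+S},\qquad S=X_1+\dots+X_Z .
\end{equation}
The argument of \cite{Sch26} bounds the kernel in A\"id\'ekon's formula above and below by comparable constants. Long chains of vertices with one child rule this out when $\lambda$ is near $1$. We therefore measure the tree against such chains. Its \emph{effective length} $L$ is the real number such that a path of length $L$ has escape probability $X$. We show that $L$ is nondecreasing in $\lambda$. For $\lambda\le1$, this fact and Jensen's inequality are enough.

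For $\lambda>1$ we write the speed as a ratio of two quadratic forms in the moments $a_n=\E\lambda^{-n(L-1/2)}$. A symmetrization inequality (Lemma~\ref{lem:sym}) shows that certain defects $e_n$, which measure the distance of $L$ from a geometric variable, are nonnegative. This is akin to the ``new better than used'' property of reliability theory. We then bound the derivative of $1/\ell$ from below by an explicit positive term plus a linear form in the $e_n$, and check that each coefficient of this form is nonnegative.

Two ingredients come from \cite{Sch26}. The identity \eqref{eq:gammaid} below is the relation $Q(\Gamma,x^2\mu)=Q(\sigma,\alpha)$ of that paper, written with random variables. The idea of using a two-parameter version of it to bound $\E|X_u-X_v|$ is also his. We prove both here, since his setting is $Z\ge4$.

\paragraph{Notation.} We write $\bar x=1-x$ and usually omit the subscript $\lambda$. We fix an independent copy $\CT'$ of $\CT$ and put $Y=X(\CT')$. A prime on a random variable means that it is evaluated on $\CT'$, and an index $i$ means that it is evaluated on the $i$-th subtree of $\CT$. Finally,
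\[
D(x,y)=\lambda-\bar x\bar y,\qquad D=D(X,Y),\qquad \Sigma=\lambda-1+S+Y .
\]

\section{A formula for $\ell'(\lambda)$}

The variable $X$ is the decreasing limit of $X^{(N)}$, where $X^{(0)}=1$ and $X^{(N+1)}$ is computed from the $X_i^{(N)}$ by \eqref{eq:rec}; see \cite[Section 4.1]{Aid14}. By induction, $X^{(N)}$ is nonincreasing in $\lambda$ and exceeds $(1-\lambda)_+$. Moreover
\[
(1-\lambda)_+<X<1\quad\text{almost surely}.
\]
For $\lambda\ge1$ the lower bound is transience. For $\lambda<1$, the equality $X=1-\lambda$ would force $\CT$ to be a single ray. From \eqref{eq:rec} we get
\begin{equation}\label{eq:SD}
S\bar X=\lambda X,\qquad D=\bar X\,\Sigma .
\end{equation}
We use two symmetries repeatedly. \emph{Swapping} $\CT$ and $\CT'$ preserves $D$. Given $Z$, the $Z$ subtrees of $\CT$ together with $\CT'$ are \emph{exchangeable}, and permuting them preserves $\Sigma$.

\begin{lemma}\label{lem:basic}
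\begin{enumerate}
\item For $x,y\in[(1-\lambda)_+,1]$ we have $\lambda\max(x,y)\le D(x,y)\le\lambda$ and $D(x,y)\ge\min(1,\lambda)\,|\lambda-1|$.
\item If $\lambda\E[1/Z]<1$, then $\E[1/X]\le(1-\lambda\E[1/Z])^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from $D(x,y)-\lambda y=\bar y(\lambda-\bar x)\ge0$ and $0\le\bar x\bar y\le1$. For the second, the inequality between harmonic and arithmetic means gives
$1/X^{(N+1)}\le1+\lambda Z^{-2}\sum_i1/X_i^{(N)}$. Take expectations, iterate, and let $N\to\infty$.
\end{proof}

Since $\E[1/Z]<1$, the second part applies in a neighbourhood of $\lambda=1$. A\"id\'ekon's formula \cite[Theorem 1.1]{Aid14} states that
\begin{equation}\label{eq:aidekon}
\ell=\frac AB,\qquad A=\E\frac{(Z-\lambda)Y}{\Sigma},\qquad B=\E\frac{(Z+\lambda)Y}{\Sigma}.
\end{equation}
It is commonly used for all $\lambda\in(0,m)$ on leafless trees. Read literally, however, the range printed in \cite{Aid14} is $\P(Z=1)<\lambda<m$, so we prove the formula for the remaining $\lambda$ in Lemma~\ref{lem:small}.

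By exchangeability and \eqref{eq:SD}, $\E[ZY/\Sigma]=\E[S/\Sigma]=\lambda\E[X/D]$, while $Y/\Sigma=\bar XY/D$. Swapping gives the symmetric form that is used in \cite{Sch26} and credited there to \cite{Rou18}:
\begin{equation}\label{eq:AB}
A=\lambda\,\E\frac{XY}{D}=\E F(X,Y),\qquad B=\lambda\,\E\frac{X+Y-XY}{D}=1+\E G(X,Y),
\end{equation}
where $F(x,y)=\lambda xy/D(x,y)$ and $G(x,y)=(1-\lambda)\bar x\bar y/D(x,y)$. We record that
\begin{equation}\label{eq:FG}
\partial_xF=\frac{\lambda y(\lambda-1+y)}{D(x,y)^2},\qquad \partial_xG=\frac{\lambda(\lambda-1)\bar y}{D(x,y)^2}.
\end{equation}

For real $l\geq 0$ let $[l]=[l]_\lambda=(\lambda^l-1)/(\lambda-1)$, with $[l]_1=l$. Define the effective length $L=L_\lambda\in(1,\infty)$ by the first of the following equations. The second is then equivalent to \eqref{eq:rec}:
\begin{equation}\label{eq:L}
X=\frac1{[L]},\qquad S=\frac1{[L-1]} .
\end{equation}

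\begin{lemma}\label{lem:L}
If $0<u<v<m$, then $L_u\le L_v$ almost surely.
\end{lemma}

\begin{proof}
It suffices to prove this, by induction on $N$, for the lengths $L^{(N)}$ associated with $X^{(N)}$. For $N=0$ both equal $1$. Put $l_\lambda=L^{(N+1)}_\lambda-1$ and $l_{\lambda,i}=L^{(N)}_{\lambda,i}$. Then $1/[l_\lambda]_\lambda=\sum_i1/[l_{\lambda,i}]_\lambda$, and in particular $l_u\le l_{u,i}$. The ratio $[l]_u/[l]_v$ is nonincreasing in $l$, because $[l]_\lambda$ is proportional to $\int_0^l\lambda^r\dd r$. Hence
\[
\frac1{[l_v]_v}\le\sum_i\frac1{[l_{u,i}]_v}\le\frac{[l_u]_u}{[l_u]_v}\sum_i\frac1{[l_{u,i}]_u}=\frac1{[l_u]_v},
\]
where the first step is the induction hypothesis. Thus $l_u\le l_v$.
\end{proof}

For $u<v$ put $\gamma_{uv}=u(X_u-X_v)/(v-u)\ge0$. The next proposition constructs $\gamma=-\lambda\partial_\lambda X$.

\begin{proposition}\label{prop:gamma}
For each $\lambda\in(0,m)$ there is a function $\gamma\ge0$ of $\CT$ with $\E\gamma\le1/\E X^2$ and the following properties.
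\begin{enumerate}
\item $\gamma_{uv}\to\gamma$ in $L^1$ as $u,v\to\lambda$ with $u<v$.
\item We have
\begin{equation}\label{eq:gammaid}
\E\frac{\gamma Y^2}{D^2}=\E\frac{X\bar XY}{D^2}.
\end{equation}
\item Almost surely $\gamma\ge\gamma^0\geq0$, where $\gamma^0$ is the value of $-\lambda\partial_\lambda(1/[l]_\lambda)$ at $l=L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma$ be the increasing limit of the iterates, started from $0$, of the recursion
\begin{equation}\label{eq:gammarec}
\gamma=\frac{\lambda}{(\lambda+S)^2}\Big(S+\sum_i\gamma_i\Big).
\end{equation}
Then $\gamma$ satisfies \eqref{eq:gammarec}. On the other hand, \eqref{eq:rec} gives
\[
\gamma_{uv}=\frac{u}{(u+S_u)(v+S_v)}\Big(S_u+\sum_i\gamma_{uv,i}\Big).
\]
Let $u,v\to\lambda$ along a sequence. Lemma~\ref{lem:two} gives $\E\gamma_{uv}\le1/\E X_v^2$, so $X_u,X_v\to X$ in $L^1$. By monotonicity in the bias they also converge almost surely. Induction on the iterates now gives $\liminf\gamma_{uv}\ge\gamma$, and Fatou's lemma gives $\E\gamma\le1/\E X^2$.

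Next we prove \eqref{eq:gammaid}. By Lemma~\ref{lem:basic}, $Y/D^2$ is bounded by a constant if $\lambda\ne1$, and by the integrable variable $1/Y$ if $\lambda=1$. So $\E[\gamma Y/D^2]<\infty$. Using \eqref{eq:gammarec} and \eqref{eq:SD}, then exchangeability, and then swapping, we get
\[
\E\frac{\gamma Y}{D^2}=\E\frac{(S+\sum_i\gamma_i)Y}{\lambda\Sigma^2}
=\E\frac{S(Y+\gamma')}{\lambda\Sigma^2}
=\E\frac{X\bar XY}{D^2}+\E\frac{\gamma Y\bar Y}{D^2}.
\]
Subtracting the last term gives \eqref{eq:gammaid}.

For the $L^1$ convergence, let $\Psi_{uv}=\E[Y_uY_v/(D_uD_v)\mid\CT]$. It lies between $\E[X_v^2]/(uv)$ and $1/(uv)$, and converges almost surely to $\E[Y^2/D^2\mid\CT]$. By \eqref{eq:two}, \eqref{eq:gammaid} and dominated convergence, $\E[(\gamma_{uv}-\gamma)\Psi_{uv}]\to0$. Also $\E(\gamma-\gamma_{uv})_+\to0$, since $\liminf\gamma_{uv}\ge\gamma$. Together these give $\E|\gamma_{uv}-\gamma|\to0$.

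Finally, Lemma~\ref{lem:L} gives $X_v\le1/[L_\lambda]_v$ for $v>\lambda$. Letting $v\downarrow\lambda$ yields $\gamma\ge\gamma^0$. We have $\gamma^0\ge0$ because $[l]_\lambda$ is nondecreasing in $\lambda$ for $l\ge1$.
\end{proof}

Lemma~\ref{lem:chain} turns this into the chain rule
\begin{equation}\label{eq:chain}
-\lambda\frac{\dd}{\dd\lambda}\E f(\lambda,X,Y)=\E\big[2\gamma\,\partial_xf-\lambda\,\partial_\lambda f\big]
\end{equation}
for symmetric $f$ that are $O(1/D)$ together with their first derivatives. By Lemma~\ref{lem:basic} this covers $F$ and $G$. In particular, \emph{$\ell$ is continuously differentiable on $(0,m)$}.

For $\lambda>1$ we need a more explicit expression. Write $\lambda=e^{2s}$ and $c=\cosh s$, and set
\[
q=\frac{\sqrt\lambda\,X}{X+\lambda-1}=\lambda^{1/2-L}\in(0,e^{-s}),\qquad a_n=\E q^n,\qquad b_n=-\tanh s\,\frac{\dd a_n}{\dd s}.
\]
Note that $a_0=1$. Put
\begin{equation}\label{eq:PM}
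P=\sum_{n\ge1}a_n^2,\qquad M=\sum_{n\ge0}a_na_{n+1},\qquad w_n=2Ma_n-P(a_{n-1}+a_{n+1}).
\end{equation}

\begin{proposition}\label{prop:formula}
For $\lambda\in(1,m)$ we have
\begin{equation}\label{eq:formula}
\frac1\ell=\frac{M/P-c}{\sinh s},\qquad
\frac{\dd}{\dd s}\frac1\ell=\frac{c\,\CN}{P^2\sinh^2s},\qquad\text{where}\quad
\CN=\sum_{n\ge1}w_nb_n-MP+\frac{P^2}{c}.
\end{equation}
Moreover,
\begin{equation}\label{eq:bfacts}
b_n\ge2n\tanh s\;\E\big[(L-\tfrac12)q^n\big],\qquad
\sum_{n\ge1}a_{n+1}b_n=\sum_{n\ge1}\frac nc\,a_n(a_n-ca_{n+1}).
\end{equation}
\end{proposition}

\begin{proof}
With $\rho=e^{-s}q=X/(X+\lambda-1)$ we have
\begin{equation}\label{eq:rho}
X=\frac{(\lambda-1)\rho}{1-\rho},\qquad\bar X=\frac{1-\lambda\rho}{1-\rho},\qquad
D=\frac{(\lambda-1)(1-qq')}{(1-\rho)(1-\rho')} .
\end{equation}
Hence $\lambda XY/D=(\lambda-1)qq'/(1-qq')$ and $\lambda X/D=(e^sq-qq')/(1-qq')$. Expanding the geometric series in \eqref{eq:AB} gives $A=2e^sP\sinh s$ and $B=2e^s(M-cP)$. This is the formula for $1/\ell$.

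Regard $q$ as a function of $(\lambda,x)$ and define $\eta$ by $\eta q=\gamma\,\partial_xq-\lambda\,\partial_\lambda q$. Explicitly,
\begin{equation}\label{eq:eta}
(\lambda-1)\rho\,(\eta+\tfrac12)=\gamma(1-\rho)^2+\lambda\rho(1-\rho).
\end{equation}
By \eqref{eq:chain}, $b_n=2n\tanh s\,\E[\eta q^n]$. This is $O(ne^{-ns})$ locally uniformly in $s$, so $P$ and $M$ may be differentiated term by term. We obtain $\tanh s\,\frac{\dd}{\dd s}(M/P)=P^{-2}\sum_nw_nb_n$, and the rest of \eqref{eq:formula} follows.

Replacing $\gamma$ by $\gamma^0$ amounts to differentiating $q=\lambda^{1/2-L}$ with $L$ held fixed. Since $\partial_xq>0$, this gives $\eta\ge L-\frac12$, which is the inequality in \eqref{eq:bfacts}. Finally, inserting \eqref{eq:rho} and \eqref{eq:eta} into \eqref{eq:gammaid} gives
\[
(\lambda-1)\,\E\Big[\frac{qq'}{(1-qq')^2}\,\eta\rho'\Big]
=\E\Big[\frac{qq'}{(1-qq')^2}\Big(1-\lambda\rho+\frac{\lambda-1}2\rho'\Big)\Big].
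\]
By swapping, the last bracket may be replaced by $1-cq'$. Now use $(\lambda-1)\rho'=2q'\sinh s$ and $qq'/(1-qq')^2=\sum_nn(qq')^n$ to get the identity in \eqref{eq:bfacts}.
\end{proof}

\section{The proof}

\subsection{The case $\lambda\le1$}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\lambda\le1$]
By \eqref{eq:FG} we have $\partial_x(F-\ell G)\ge0$. Apply \eqref{eq:chain} to $F$ and $G$, and replace $\gamma$ by the smaller $\gamma^0$. This gives
\begin{equation}\label{eq:frozen}
-\lambda B\ell'\ge\E\big[-\dot F+\ell\,\dot G\big],
\end{equation}
where the dot denotes $\lambda\partial_\lambda$ with $L$ and $L'$ held fixed. Put $K=L+L'-1$. From $\bar X=\lambda[L-1]/[L]$ we find $D=\lambda[K]/([L][L'])$, so that
\[
F=\frac1{[K]},\qquad G=\frac{\lambda(1-\lambda^{L-1})(1-\lambda^{L'-1})}{1-\lambda^K}.
\]
We claim that
\begin{equation}\label{eq:pointwise}
-\dot F\ge\frac{1-F}2,\qquad-\dot G\le\frac{\lambda\bar X\bar Y}{D}.
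\end{equation}
By continuity in $\lambda$ at fixed $L,L'$, we may assume $\lambda=e^{-\theta}$ with $\theta>0$. The function $\tau(l)=l/(e^{\theta l}-1)$ is convex and decreasing, with $\tau(0)=1/\theta$, and $\lambda\partial_\lambda\log(1-\lambda^l)=-\tau(l)$. For $l\ge1$ and $y=\theta l$,
\[
-\tau'(l)=\frac{ye^y-e^y+1}{(e^y-1)^2}\ge\frac{ye^{-y}}{2(1-e^{-y})}\ge\frac{\theta e^{-y}}{2(1-e^{-\theta})}=\frac12\,\partial_l[l].
\]
The first inequality is $\tanh(y/2)\le y/2$, and the second holds because $y/(1-e^{-y})$ is increasing. Integrating over $l\in[1,K]$ gives $-\dot F/F=\tau(1)-\tau(K)\ge([K]-1)/2$, which is the first claim. For the second, we use convexity twice and then $2/\theta\le\coth(\theta/2)=1+2\tau(1)$:
\[
-\dot G/G=\tau(L-1)+\tau(L'-1)-\tau(K)-1\le2\tau(0)-\tau(1)-1\le\tau(1)=\frac\lambda{1-\lambda}.
\]
This proves \eqref{eq:pointwise}. With $J=\E[\bar X\bar Y/D]$ we have $B=1+(1-\lambda)J$, and \eqref{eq:frozen} yields
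\begin{equation}\label{eq:AJ}
-\lambda B\ell'\ge\frac{1-A}2-A\,\frac{\lambda J}{1+(1-\lambda)J}.
\end{equation}

It remains to bound $J$ and $A$. Let $r=\bar X/X$ and $r_0=\E r$, which is positive and finite by Lemma~\ref{lem:basic}. We have
\[
\frac{\bar X\bar Y}{D}=\frac{rr'}{\lambda(1+r)(1+r')-rr'} .
\]
This is concave in each of $r,r'$ on the range $(1-\lambda)\max(r,r')\le\lambda$ in which they lie. Jensen's inequality, applied twice, gives $J\le r_0^2/(\lambda(1+r_0)^2-r_0^2)$. Equivalently,
\[
\frac{\lambda J}{1+(1-\lambda)J}\le\frac{r_0^2}{1+2r_0}.
\]
Next, $\Sigma\ge Z(1-\lambda)$. So \eqref{eq:aidekon}, exchangeability and Lemma~\ref{lem:basic} give
\[
A=\E\Big[\frac{Z-\lambda}{Z+1}\cdot\frac{\Sigma+1-\lambda}{\Sigma}\Big]\le\E\frac{Z-\lambda}{Z}\le\frac1{\E[1/X]}=\frac1{1+r_0}.
\]
Inserting both bounds into \eqref{eq:AJ}, we conclude that
\[
-\lambda B\ell'(\lambda)\ge\frac{r_0}{2(1+r_0)(1+2r_0)}>0.\qedhere
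\]
\end{proof}

\subsection{Inequalities for the moments}

In this subsection and the next, $\lambda=e^{2s}\in(1,m)$. We set
\[
\qn n=\frac{\sinh ns}{\sinh s},\qquad\kappa_n=\frac{n}{c\qn n},\qquad\pi_n=a_na_{n+1},\qquad d_n=a_n-a_{n+1}.
\]
The sequence $(\kappa_n)_{n\ge1}$ is decreasing. Since $n\tanh s\ge\tanh ns$, we have $\kappa_n\ge1/\cosh ns\ge e^{-ns}$. Define
\begin{equation}\label{eq:defects}
e_n=\qn na_n-\qn{n+1}a_{n+1}+\pi_n,\qquad b_n^\circ=\kappa_na_n(\cosh ns-a_n),\qquad\beta_n=b_n-b_n^\circ .
\end{equation}
Note that $e_0=0$. From $\qn{n\pm1}=c\qn n\pm\cosh ns$ one checks that, for $n\ge1$,
\begin{align}
a_{n+1}b_n^\circ&=\frac nc\,a_n(a_n-ca_{n+1})-\kappa_na_ne_n,\label{eq:circ1}\\
(a_{n-1}+a_{n+1})b_n^\circ&=n(\pi_{n-1}-\pi_n)-\kappa_na_n(e_{n-1}+e_n).\label{eq:circ2}
\end{align}
The signs of $e_n$ and $\beta_n$ come from the following lemma. Let $t(x)=\log(1+(\lambda-1)/x)$ for $x>0$. Then $t$ is decreasing and $xt(x)$ is increasing.

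\begin{lemma}\label{lem:sym}
Let $k(r,r')$ be an integrable antisymmetric function on $(0,\infty)^2$ which, on $\{r\le r'\}$, is nonnegative and nonincreasing in $r$. Put
\[
\Phi(x,y)=\int_0^{t(x)}\!\!\int_0^{t(y)}k(r,r')\,\dd r'\,\dd r .
\]
Then $\E\Phi(S,Y)\ge0$.
\end{lemma}

\begin{proof}
The function $\Phi$ is bounded and antisymmetric. By exchangeability it suffices to show that
\begin{equation}\label{eq:sum}
\sum_{j=0}^n\Phi(\sigma-x_j,x_j)\ge0,\qquad\text{where }\sigma=x_0+\dots+x_n,
\end{equation}
for all $n\ge1$ and all $x_0,\dots,x_n>0$. For $x\ge y$, antisymmetry of $k$ gives
\[
\Phi(x,y)=\int_0^{t(x)}\!\!\int_{t(x)}^{t(y)}k(r,r')\,\dd r'\,\dd r\ge0 .
\]
So \eqref{eq:sum} is clear unless one variable, say $x_0$, exceeds the sum $y=\sigma-x_0$ of the others. In that case $t(\sigma-x_j)\le t(x_0)\le t(y)\le t(x_j)$ for $j\ge1$. Since $k$ is nonincreasing in $r$,
\[
\Phi(\sigma-x_j,x_j)\ge\int_0^{t(\sigma-x_j)}\!\!\int_{t(x_0)}^{t(y)}k(r,r')\,\dd r'\,\dd r\ge\frac{t(\sigma-x_j)}{t(x_0)}\,\Phi(x_0,y).
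\]
Moreover $t(\sigma-x_j)/t(x_0)\ge x_0/(\sigma-x_j)\ge x_j/y$, the last step being $(x_0-x_j)(y-x_j)\ge0$. Hence the terms with $j\ge1$ add up to at least $\Phi(x_0,y)$. The term $j=0$ equals $-\Phi(x_0,y)$.
\end{proof}

\begin{proposition}\label{prop:defects}
For all $n\ge1$ we have $e_n\ge0$ and $\beta_n\ge\frac n{n+1}\kappa_ne_n$. Furthermore,
\begin{equation}\label{eq:betasum}
\sum_{n\ge1}a_{n+1}\beta_n=\sum_{n\ge1}\kappa_na_ne_n .
\end{equation}
\end{proposition}

\begin{proof}
The identity follows from \eqref{eq:bfacts} and \eqref{eq:circ1}. For the inequalities, consider
\[
k_1=e^{-n(r+r')}(e^{-r}-e^{-r'}),\qquad k_2=e^{-n(r+r')}(r'-r).
\]
Both $k_1$ and $k_2-k_1=e^{-n(r+r')}\int_r^{r'}(1-e^{-u})\,\dd u$ satisfy the hypotheses of Lemma~\ref{lem:sym}. The corresponding functions therefore satisfy $\E\Phi_2(S,Y)\ge\E\Phi_1(S,Y)\ge0$. With $g_n=1-e^{-nt}$ and $h_n=te^{-nt}$,
\[
\Phi_1(x,y)=\frac{g_{n+1}(x)g_n(y)-g_n(x)g_{n+1}(y)}{n(n+1)},\qquad
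\Phi_2(x,y)=\frac{h_n(x)g_n(y)-g_n(x)h_n(y)}{n^2}.
\]
By \eqref{eq:L}, $t(S)=-\log q-s$ and $t(Y)=-\log q'+s$, where $-\log q=2s(L-\frac12)$. As $S$ and $Y$ are independent, we obtain
\begin{align*}
n(n+1)\,\E\Phi_1(S,Y)&=2e_n\sinh s,\\
n^2\,\E\Phi_2(S,Y)&=4s\sinh(ns)\,\E\big[(L-\tfrac12)q^n\big]-2s\,a_n(\cosh ns-a_n).
\end{align*}
The first line gives $e_n\ge0$. The second line and \eqref{eq:bfacts} give
\[
\beta_n\ge\frac{\kappa_nn^2}{2s}\,\E\Phi_2(S,Y)\ge\frac{n}{n+1}\,\frac{\sinh s}{s}\,\kappa_ne_n\ge\frac n{n+1}\kappa_ne_n .\qedhere
\]
\end{proof}

We next control the weights $w_n$ from \eqref{eq:PM}. Put
\[
R=M-P=\sum_{j\ge0}a_{j+1}d_j,\qquad\omega_n=\frac{w_n}{a_{n-1}+a_{n+1}},\qquad\Omega=\min\Big(2R,\frac{w_1}{a_2}\Big).
\]

\begin{lemma}\label{lem:weights}
We have $0<\omega_1\le\omega_2\le\dots\le R$. For every $j\ge1$ we have $w_j\ge\Omega a_{j+1}$ and
\begin{equation}\label{eq:coeff}
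\Omega\,(a_j+jd_j)\ge\omega_j\,(a_j+a_{j+1}-jd_{j-1})+(j+1)(R-\omega_j)\,\pi_j .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the sequence $(a_n)$.} As a moment sequence, $(a_n)$ is convex and log-convex. For $n\ge1$, the inequality $e_n\ge0$ gives
\[
\frac{a_n}{a_{n+1}}\ge\frac{\qn{n+1}-a_n}{\qn n}\ge\frac{n+1-a_n}{n},
\]
because $\qn n/n$ is increasing and at least $1$. This can be written in either of the forms
\begin{equation}\label{eq:star}
nd_n\ge a_{n+1}(1-a_n),\qquad(n+1)d_n\ge a_n(1-a_{n+1}),
\end{equation}
and it also says that $na_n/(1-a_n)$ is nonincreasing. Consequently
\begin{equation}\label{eq:pi}
\pi_j\le\frac{a_1}{d_0}\,d_j\quad(j\ge0),\qquad M\le\frac{a_1}{d_0},\qquad a_2\le\frac{a_1}{2-a_1}.
\end{equation}

\emph{Step 2: the $\omega_n$.} The ratio $(a_{n-1}+a_{n+1})/a_n$ is the mean of $q+1/q$ under the law tilted by $q^n$. It is thus nonincreasing in $n$ and at least $2$. Hence $\omega_n$ is nondecreasing and at most $R$. By \eqref{eq:pi},
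\begin{equation}\label{eq:gap}
R-\omega_1=M\Big(1-\frac{2a_1}{1+a_2}\Big)\le Md_0^2\le a_1d_0 .
\end{equation}
Log-convexity gives, for $k\ge0$,
\[
\sum_{j\ge k}a_{j+1}d_j=\sum_{j\ge k}\frac{a_{j+1}}{a_j+a_{j+1}}(a_j^2-a_{j+1}^2)\ge\frac{a_{k+1}a_k^2}{a_k+a_{k+1}}\ge\frac{\pi_k}2 .
\]
The case $k=0$ gives $R\ge a_1/2$. The case $k=1$ and \eqref{eq:gap} give $\omega_1\ge a_1a_2/2>0$.

\emph{Step 3: the constant $\Omega$.} The polynomial $p(y)=2My-P(1+y^2)-\Omega y^2$ is concave, with $p(0)<0\le p(1)$. So there is $y_0\in(0,1]$ such that $p\le0$ on $[0,y_0]$ and $p\ge0$ on $[y_0,1]$. Therefore
\[
w_j-\Omega a_{j+1}=\E[q^{j-1}p(q)]\ge y_0^{j-1}\,\E p(q)=y_0^{j-1}(w_1-\Omega a_2)\ge0 .
\]
We also claim that
\begin{equation}\label{eq:Omega}
\Omega\ge2\omega_1,\qquad\Omega\ge a_1^2,\qquad\Omega\ge R\,\frac{1+a_2}{2-a_2}.
\end{equation}
All three bounds hold for $2R$ by Step 2. For $w_1/a_2=\omega_1(1+a_2)/a_2$ the first is clear. The second follows from $\omega_1\ge a_1a_2/2$ and $1+a_2\ge2a_1$. The third follows from
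\[
(2-a_2)\,\omega_1=a_2\omega_1+2(1-a_2)\,\omega_1\ge a_2(\omega_1+a_1d_0)\ge a_2R .
\]

\emph{Step 4: proof of \eqref{eq:coeff}.} The right side is affine in $\omega_j\in[\omega_1,R]$. It suffices to check the value $\omega_1$ for all $j\ge1$, and the value $R$ for $j\ge2$.

At $\omega_1$, convexity gives $a_j-jd_{j-1}\le a_{j+1}$. By \eqref{eq:gap}, \eqref{eq:pi} and \eqref{eq:Omega}, the right side is then at most
\[
2\omega_1a_{j+1}+(j+1)a_1^2d_j\le\Omega\big(a_{j+1}+(j+1)d_j\big)=\Omega(a_j+jd_j).
\]
At $R$, with $j\ge2$, \eqref{eq:star} gives $jd_{j-1}\ge a_j(1-a_j)$ and $jd_j\ge a_{j+1}(1-a_j)$. Hence
\[
\frac{a_j+a_{j+1}-jd_{j-1}}{a_j+jd_j}\le\frac{a_{j+1}+a_j^2}{a_j+a_{j+1}(1-a_j)}\le\frac{1+a_j}{2-a_j}\le\frac{1+a_2}{2-a_2}\le\frac\Omega R .
\]
In the second step we used that the fraction is increasing in $a_{j+1}$, and that $a_{j+1}\le a_j$.
\end{proof}

\subsection{The case $\lambda>1$}

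We compare $b_n$ with a sequence $b_n^*$ for which $\CN$ can be computed exactly. Put
\[
H_k=\sum_{j<k}\pi_j,\qquad M_k=M-H_k,\qquad b_n^*=\frac{a_nH_n}{M},\qquad
\alpha_k=e^{-ks}a_k,\qquad\varepsilon_k=\sum_{j<k}e_j .
\]
Since $\pi_j(H_j+H_{j+1})=H_{j+1}^2-H_j^2$, we have for $k\ge1$
\begin{equation}\label{eq:startail}
\sum_{n\ge k}(a_{n-1}+a_{n+1})b_n^*=\frac{\pi_{k-1}H_k+M^2-H_k^2}{M}=M_k+\pi_{k-1}+\frac{M_kH_{k-1}}{M}.
\end{equation}

\begin{lemma}\label{lem:star}
We have $\CN^*:=\sum_{n\ge1}w_nb_n^*-MP+P^2/c>0$.
\end{lemma}

\begin{proof}
For $k=1$ the sum in \eqref{eq:startail} equals $M$. Hence
\[
\sum_nw_nb_n^*=2\sum_na_n^2H_n-PM=MP-2\sum_na_n^2M_n .
\]
Also $P^2=\sum_{n\ge1}a_n^2\sum_{j\ge n}(a_j^2+a_{j+1}^2)$. Therefore
\[
c\,\CN^*=\sum_{n\ge1}a_n^2\sum_{j\ge n}\big(a_j^2+a_{j+1}^2-2c\pi_j\big)
=\sum_{n\ge1}a_n^2\sum_{j\ge n}(e^{-s}a_j-a_{j+1})(e^sa_j-a_{j+1}).
\]
Every term is positive, because $0<q<e^{-s}$.
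\end{proof}

\begin{lemma}\label{lem:tails}
For every $k\ge1$,
\[
T_k:=\sum_{n\ge k}(a_{n-1}+a_{n+1})(b_n^\circ-b_n^*)\ge-\alpha_{k-1}\alpha_k\varepsilon_k-\sum_{j\ge k}\kappa_j(a_j+a_{j+1})e_j .
\]
\end{lemma}

\begin{proof}
Sum \eqref{eq:circ2} over $n\ge k$ and subtract \eqref{eq:startail}. Using $\kappa_{j+1}\le\kappa_j$ and $e_j\geq0$, we get
\begin{equation}\label{eq:Tk}
T_k\ge(k-1)\pi_{k-1}-\kappa_ka_ke_{k-1}-\frac{M_kH_{k-1}}M-\sum_{j\ge k}\kappa_j(a_j+a_{j+1})e_j .
\end{equation}
To bound the third term, let $z_n=\qn na_n/(1-\alpha_n)$ for $n\ge1$. From $e^{-js}\qn{j+1}-e^{-(j+1)s}\qn j=1$ one checks that
\[
z_j-z_{j+1}=\frac{e_j}{(1-\alpha_j)(1-\alpha_{j+1})}\quad(j\ge1),\qquad
z_{j+1}(\alpha_j-\alpha_{j+1})-\pi_j=\frac{\alpha_{j+1}e_j}{1-\alpha_{j+1}}\quad(j\ge0).
\]
Both expressions are nonnegative. With $z=z_k$ it follows that $\pi_j\le z(\alpha_j-\alpha_{j+1})$ for all $j\ge k-1$. In particular $M_k\le z\alpha_k$.

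Put $U=\qn ka_k-\pi_{k-1}$. Since $\qn ka_k=z(1-\alpha_k)$, we have $U\ge z(1-\alpha_{k-1})\ge0$. Summing the definition of $e_j$ gives $H_k=z(1-\alpha_k)+\varepsilon_k$, and so $H_{k-1}=U+\varepsilon_k$. As $M_k/M=M_k/(H_k+M_k)\le z\alpha_k/(z+\varepsilon_k)$, we obtain
\[
\frac{M_kH_{k-1}}{M}\le\alpha_k\,\frac{z(U+\varepsilon_k)}{z+\varepsilon_k}
=\alpha_k\Big(U+\varepsilon_k\,\frac{z-U}{z+\varepsilon_k}\Big)\le\alpha_kU+\alpha_{k-1}\alpha_k\varepsilon_k .
\]
Finally, $e_{k-1}=\qn{k-1}a_{k-1}-U$, so
\[
(k-1)\pi_{k-1}-\kappa_ka_ke_{k-1}-\alpha_kU=\big(k-1-\kappa_k\qn{k-1}\big)\pi_{k-1}+(\kappa_k-e^{-ks})a_kU .
\]
This is nonnegative, because $\kappa_k\qn{k-1}\le k-1$ and $\kappa_k\ge e^{-ks}$. Inserting the last two displays into \eqref{eq:Tk} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\lambda>1$]
By \eqref{eq:formula} we must show that $\CN>0$. We have
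\[
\CN=\CN^*+\sum_{n\ge1}w_n(b_n^\circ-b_n^*)+\sum_{n\ge1}w_n\beta_n ,
\]
and all series converge absolutely. Put $\omega_0=0$. Summation by parts turns the first sum into $\sum_{k\ge1}(\omega_k-\omega_{k-1})T_k$, and the increments of $\omega$ are nonnegative by Lemma~\ref{lem:weights}. Moreover,
\[
\sum_{k>j}(\omega_k-\omega_{k-1})\,\alpha_{k-1}\alpha_k\le(R-\omega_j)\,\alpha_j\alpha_{j+1}\le(R-\omega_j)\,\kappa_j\pi_j .
\]
Lemma~\ref{lem:tails} therefore gives
\[
\sum_{n\ge1}w_n(b_n^\circ-b_n^*)\ge-\sum_{j\ge1}\kappa_je_j\Big[\omega_j(a_j+a_{j+1})+(R-\omega_j)\pi_j\Big].
\]
For the second sum, write $w_n=(w_n-\Omega a_{n+1})+\Omega a_{n+1}$. The first part is nonnegative, so Proposition~\ref{prop:defects} gives
\[
\sum_{n\ge1}w_n\beta_n\ge\sum_{j\ge1}\kappa_je_j\Big[\frac j{j+1}(w_j-\Omega a_{j+1})+\Omega a_j\Big].
\]
Add the two bounds and use $w_j=\omega_j(a_{j-1}+a_{j+1})$. The result is
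\[
\CN-\CN^*\ge\sum_{j\ge1}\frac{\kappa_je_j}{j+1}\Big[\Omega(a_j+jd_j)-\omega_j(a_j+a_{j+1}-jd_{j-1})-(j+1)(R-\omega_j)\pi_j\Big].
\]
Each term is nonnegative by \eqref{eq:coeff}. Hence $\CN\ge\CN^*>0$ by Lemma~\ref{lem:star}.
\end{proof}

\begin{remark}
The following formal limit motivates the comparison with $b_n^*$; it is not used in the proof. If $Z\in\{1,\infty\}$, then $L$ is geometric and all $e_n$ and $\beta_n$ vanish. If in addition $\lambda\to1$ and $\P(Z=\infty)\sim z(\lambda-1)$, then $a_n\to z/(z+n)$ and $\CN\to z^4\big(\psi'(1+z)^2+\psi''(1+z)\big)$, where $\psi$ is the digamma function. Positivity of $(\psi')^2+\psi''$ is a known inequality (see \cite{Alz04}), and Lemma~\ref{lem:star} is modelled on its proof by telescoping.
\end{remark}

\subsection{Monotonicity in the offspring law}

\begin{proof}[Proof of Theorem~\ref{thm:offspring}]
Couple the trees so that $\CT\subset\tilde\CT$. Then $X\le\tilde X$. The inequality is strict with positive probability. Indeed, otherwise $\E S=\E\tilde S$ by \eqref{eq:rec}, so that $\E Z=\E\tilde Z$, and the two laws would coincide.

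If $\lambda\le1$, then \eqref{eq:AB} and \eqref{eq:FG} give $\tilde A>A$ and $\tilde B\le B$, so $\tilde\ell>\ell$.

If $\lambda>1$, then $\tilde a_n>a_n$ for all $n\ge1$. Let $C=\max(M/P,\tilde M/\tilde P)$. By Lemma~\ref{lem:weights} we have $w_n>0$ and $\tilde w_n>0$. Hence $2Ca_n>a_{n-1}+a_{n+1}$, and likewise for $\tilde a$. It follows that
\[
(C\tilde P-\tilde M)-(CP-M)=\sum_{n\ge1}(\tilde a_n-a_n)\Big[C(a_n+\tilde a_n)-\frac{a_{n-1}+a_{n+1}+\tilde a_{n-1}+\tilde a_{n+1}}2\Big]>0 .
\]
Since $CP-M\ge0$, we get $C>\tilde M/\tilde P$. This means that $M/P>\tilde M/\tilde P$, and \eqref{eq:formula} gives $\tilde\ell>\ell$.
\end{proof}

\appendix
\section{Some technical lemmas}

This appendix contains the three auxiliary statements used in Section 2. The first is the counterpart of the Lipschitz estimate in \cite[Appendix A]{Sch26}.

\begin{lemma}\label{lem:two}
For $0<u<v<m$,
\begin{equation}\label{eq:two}
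\E\frac{\gamma_{uv}Y_uY_v}{D_uD_v}=\E\frac{X_uY_v\bar Y_u}{D_uD_v}.
\end{equation}
In particular, $\E\gamma_{uv}\le1/\E X_v^2$.
\end{lemma}

\begin{proof}
Let $W=1/(D_uD_v)$. By Lemma~\ref{lem:basic}, all integrands below are bounded. Exchangeability gives $\E[S_uY_v/(\Sigma_u\Sigma_v)]=\E[S_vY_u/(\Sigma_u\Sigma_v)]$. By \eqref{eq:SD} and swapping, this reads
\[
u\,\E[X_u\bar X_vY_vW]=v\,\E[X_v\bar X_uY_uW]=v\,\E[X_uY_v\bar Y_uW].
\]
Swapping also gives $\E[X_uX_vY_vW]=\E[X_vY_uY_vW]$. So the left side equals
\[
u\,\E[X_uY_v\bar Y_uW]+u\,\E[(X_u-X_v)Y_uY_vW],
\]
and \eqref{eq:two} follows. By Lemma~\ref{lem:basic}, the right side of \eqref{eq:two} is at most $1/(uv)$, and the left side is at least $\E\gamma_{uv}\,\E X_v^2/(uv)$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $I\subset(0,m)$ be an open interval. Let $f(\lambda,x,y)$ be symmetric in $x,y$ and continuously differentiable on $\{\lambda\in I,\ (1-\lambda)_+<x,y\le1\}$. Suppose that $f$ and its first derivatives are $O(1/D(x,y))$, locally uniformly in $\lambda$. Then $\E f(\lambda,X,Y)$ is continuously differentiable on $I$, and \eqref{eq:chain} holds.
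\end{lemma}

\begin{proof}
The domain is convex. Fix $\lambda\in I$, let $u<v$ be close to $\lambda$, and consider the segment from $(u,X_u,Y_u)$ to $(v,X_v,Y_v)$. By Lemma~\ref{lem:basic}, on this segment $1/D$ is at most $\min(\Upsilon,\Upsilon')$ for an integrable function $\Upsilon$ of $\CT$. If $\lambda\ne1$, we can take $\Upsilon$ constant. If $\lambda=1$, we take $\Upsilon=2/X_{\lambda_1}$ with $1<\lambda_1<1/\E[1/Z]$. Now
\[
u\,\frac{f(u,X_u,Y_u)-f(v,X_v,Y_v)}{v-u}=\gamma_{uv}f_x+\gamma'_{uv}f_y-uf_\lambda ,
\]
where $f_x,f_y,f_\lambda$ are the averages of the partial derivatives over the segment. These averages converge almost surely as $u,v\to\lambda$. They are bounded by a multiple of $\Upsilon'$, which is independent of $\CT$, and by a multiple of $\Upsilon$, which is independent of $\CT'$. Proposition~\ref{prop:gamma} and dominated convergence give \eqref{eq:chain}. The difference quotients converge as $u$ and $v$ tend to $\lambda$ jointly, so the derivative is continuous.
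\end{proof}

\begin{lemma}\label{lem:small}
Formula \eqref{eq:aidekon} holds if $\lambda<1$ and $\P(Z=1)>0$.
\end{lemma}

\begin{proof}
Let $I=[1-\lambda,1]$. For $x\in I$, modify the walk so that on stepping to $o^*$ it is sent back to $o$ with probability $\bar x/\lambda$, and is killed otherwise. For $n\ge0$, let $N_n$ be the number of its steps from level $n$ to level $n-1$, and let $V_n(x)$ be the annealed expectation of $N_n$.

First take $x=1$. Then $\P(N_n\ge j)\le\lambda^j$, since $\bar X\le\lambda$ at every vertex. The walk survives with probability $\E X$. On survival, $\sum_{k=1}^n(2N_k+1)$ lies between the first and the last time at level $n$, so it is asymptotic to $n/\ell$. If the walk is killed, $\sum_kN_k$ is finite. By uniform integrability,
\begin{equation}\label{eq:cesaro}
\frac1n\sum_{k=1}^nV_k(1)\longrightarrow\frac{\E X}2\Big(\frac1\ell-1\Big).
\end{equation}

For general $x$, the quenched expectation of $N_n$ depends on $x$ only through the expected number of visits to $o$, which is $(\lambda+Z)/(\lambda-1+x+S)$. As $S\ge1-\lambda$, the functions $V_n$ are uniformly bounded and uniformly Lipschitz on $I$. Also
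\[
V_0(x)=\E\frac{\lambda}{\lambda-1+x+S}=\lambda\,\E\frac{\bar Y}{D(x,Y)} .
\]
From $o$, the walk reaches the $i$-th child with probability $1/(\lambda+x+S-X_i)$, and this does not depend on the $i$-th subtree. Decomposing according to the children of $o$, we get $V_{n+1}=\CK V_n$, where
\[
\CK f(x)=\E\Big[\frac{Z}{\lambda+x+\hat S}\,f\Big(\frac{x+\hat S}{\lambda+x+\hat S}\Big)\Big],\qquad\hat S=X_1+\dots+X_{Z-1}.
\]
This is a bounded positive operator on $C(I)$. Let $h(x)=\E[Y/D(x,Y)]>0$. Exchangeability and the algebra behind \eqref{eq:SD} give
\[
\CK h(x)=\E\frac{S}{\lambda(\lambda-1+x+S)}=h(x),\qquad\E[X\,\CK f(X)]=\E[Xf(X)].
\]

Let $V$ be a subsequential uniform limit of $n^{-1}\sum_{k=1}^nV_k$, so that $\CK V=V$. Since $\P(Z=1)>0$, if $V/h$ attains its maximum at $x$, then it also attains it at $x/(\lambda+x)$. Iterating, it attains it at $1-\lambda$. The same holds for the minimum, so $V/h$ is constant. Its value is
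\[
\frac{\E[XV_0(X)]}{\E[Xh(X)]}=\lambda\,\frac{\E[X\bar Y/D]}{\E[XY/D]}.
\]
As $h(1)=\E X/\lambda$, \eqref{eq:cesaro} gives $1/\ell=1+2\,\E[X\bar Y/D]/\E[XY/D]$. By \eqref{eq:AB}, this equals $B/A$.
\end{proof}

\end{document}
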